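# Planar Reachability under Many Failures via Vertex Sparsifiers

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a reachability oracle for directed planar graphs that tolerates any number of vertex and edge failures. It is deterministic and is built in $\tilde O(n)$ time and space, without knowing the number of failures. It has the following guarantees.

(1) Given $k$ failed vertices or edges and two vertices $s,t$, it decides in $\tilde O(k^3)$ time whether $s$ still reaches $t$. Near-linear space with polylogarithmic query time was previously known only for one failure. For two failures, the best query time in near-linear space was $\tilde O(\sqrt n)$.

(2) On acyclic planar graphs, the space is $O(n\log n)$ and the query time is $O(k\log^2 n)$. Both are optimal up to logarithmic factors.

(3) A batch of $k$ failures and arbitrary edge insertions is handled in $\tilde O(k^4)$ time. This gives fully dynamic all-pairs reachability in planar digraphs with query time $\tilde O(n^{\epsilon})$ and amortized update time $\tilde O(n^{1-\epsilon/4})$.

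We start from the idea of Chen, Goranci, Henzinger, Peng and Saranurak of a vertex sparsifier to which terminals can be added with few changes. The nodes of our sparsifier are entire directed paths, and a search on it can return to one node many times. We prevent this with planar duality, which turns the failures into a few insertions.

## 1 Introduction

A reachability oracle stores a digraph so that one can quickly decide whether a vertex $s$ reaches a vertex $t$. For planar digraphs this problem is solved. Thorup [Tho04] obtained constant query time with $O(n\log n)$ space, and Holm, Rotenberg and Thorup [HRT15] reduced the space to $O(n)$.

Much less is known when the query also names a set $F$ of failed vertices and edges. For $|F|=1$, Italiano, Karczmarz and Parotsidis [IKP21] obtained $O(n\log n)$ space and $O(\log n)$ query time. Boneh, Chechik, Golan, Mozes and Weimann [BCG+25] later gave a labeling scheme with polylogarithmic labels for this case.

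Already for $|F|=2$, the published bounds are polynomially worse. Near-linear space comes with $\tilde O(\sqrt n)$ query time [CMT22], and fast queries come with quadratic space [BS19]. This leaves the following question.

> Does every planar digraph have a reachability oracle of near-linear size that handles $k$ failures in time $\mathrm{poly}(k,\log n)$?

We answer this question positively. Throughout, $\tilde O(\cdot)$ hides a fixed power of $\log n$ that does not depend on $k$. The input has no loops or repeated arcs, and all algorithms are deterministic. Our results are as follows.

1. **Any number of failures.** After $\tilde O(n)$ preprocessing, a query with $k$ vertex or edge failures takes $\tilde O(k^3)$ time (Theorem 5.1).
2. **Acyclic graphs.** After $O(n\log n)$ preprocessing, such a query takes $O(k\log^2 n)$ time (Theorem 5.1).
3. **Insertions.** A query with $k$ failures and insertions takes $\tilde O(k^4)$ time, even if the insertions destroy planarity (Corollary 5.2). For every $1\le k\le n$, this gives a fully dynamic oracle with amortized update time $\tilde O(n/k)$ and query time $\tilde O(k^4)$ (Corollary 5.3).

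The cubic dependence on $k$ is not known to be necessary. The dynamic corollary combines small query time with truly sublinear update time, but it does not bring both below $\sqrt n$.

### 1.1 Related work

**Failures in planar digraphs.** The closest results are the single-failure structures [IKP21, BCG+25] and the exact distance oracles of Charalampopoulos, Mozes and Tebeka [CMT22]. The latter have query time $\tilde O(\sqrt{kn})$ in near-linear space. For constant $k$, they also achieve query time $\tilde O(q)$ in space $\tilde O(n^{k+3/2}/q^{2k+1})$, for $1\le q\le\sqrt n$.

| Reference | Failures | Space | Query time |
|---|---|---|---|
| [IKP21] | $1$ | $O(n\log n)$ | $O(\log n)$ |
| [CMT22] | any $k$ | $\tilde O(n)$ | $\tilde O(\sqrt{kn})$ |
| [BS19] (all digraphs, randomized) | any $k$ | $\tilde O(n^2)$ | $\tilde O(k^{\omega})$ |
| This paper | any $k$ | $\tilde O(n)$ | $\tilde O(k^3)$ |
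| This paper (acyclic) | any $k$ | $O(n\log n)$ | $O(k\log^2 n)$ |

Here $\omega$ is the exponent of matrix multiplication.

**Dynamic planar reachability.** Subramanian [Sub93] achieved $\tilde O(n^{2/3})$ time per update and query. Diks and Sankowski [DS07] achieved $\tilde O(\sqrt n)$ when updates respect a fixed embedding. Recently, Karczmarz and Włodarczyk [KW26] obtained $O(n^{0.664})$ in general and $O(n^{0.49})$ offline.

**Vertex sparsifiers.** Chen, Goranci, Henzinger, Peng and Saranurak [CGH+20] treat a vertex sparsifier as a data structure. The vertices touched by an update or query are made terminals, and each new terminal changes the sparsifier only slightly. The query is then solved on the sparsifier. They apply this scheme to cuts, distances and effective resistances in undirected graphs.

For directed planar reachability, a planar sparsifier for $k$ terminals may need $\Omega(k^2)$ vertices [KW26]. Thorup's oracle yields a nonplanar one of near-linear size. However, its edges stand for paths that may pass through a failed vertex, and it records no alternatives.

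**Ideas used from earlier work.** The terminal-addition scheme, its use for insertions, and periodic rebuilding follow [CGH+20]. Layering, directed path separators, and remembering only the earliest reached vertex of a path come from [Tho04]. Jain and Tewari [JT23] use a related earliest-crossing rule in a space-efficient search. Opening a recursive decomposition around the failures is as in [CMT22]. The correspondence between strong connectivity under deletions and dual cycles under insertions was used by Italiano, Karczmarz, Łącki and Sankowski [IKŁS17].

### 1.2 Technical Overview

Given a query, we make $s$, $t$ and all failed vertices terminals. Each new terminal splits $O(\log n)$ regions of a precomputed decomposition. The boundary of each resulting region consists of $O(1)$ directed paths, and terminals occur only at its corners. So the precomputed information about a region remains valid when terminals fail.

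The boundaries form $h=O(k\log n)$ disjoint directed paths, which we call *tracks*. To search from $s$, we keep the earliest reached vertex of each track. A table lookup carries this position across a region to the neighboring tracks. In an acyclic graph we process positions in topological order, and each track is handled once.

With cycles, this search can be very slow. A path may leave a track, return to it one position earlier, leave again, and repeat this $\Omega(n)$ times. But each such return closes a directed cycle. Suppose that whenever we reach a track, we *retreat* to its earliest vertex in the same strongly connected component of $G-F$. Then no chain of improvements visits a track twice, and the search ends within $h$ rounds (Section 2).

Retreating may seem as hard as the original problem, since it depends on strong connectivity after the failures. Planar duality removes this circularity. An edge lies on no directed cycle exactly when its dual edge lies on one, and a failure only *adds* connections to the dual. So the edges that stop a retreat can be described by paths in the original dual that start and end at failures.

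We apply the same decomposition to the dual, where nothing fails. It describes these edges as a union of $\tilde O(k)$ orthogonal ranges, and a retreat then takes $\tilde O(k)$ range searches (Section 4).

## 2 Failure Oracles via Track Sparsifiers

This section reduces a query to two primitives. It does not use planarity. Vertices on a directed path are compared by position, so $x\le y$ means that $x$ is not later than $y$.

**Definition 2.1 (Track sparsifier).** Let $H$ be a digraph and $T\subseteq V(H)$ a set of terminals. A *track sparsifier* of $(H,T)$ is a family of vertex-disjoint directed paths of $H$, called *tracks*, in which every terminal forms a one-vertex track. Each track vertex $x$ also has a set $\mathrm{Moves}(x)$ of track vertices. We require two properties.

1. *Soundness.* For each $y\in\mathrm{Moves}(x)$, there is a path from $x$ to $y$ with no internal vertex in $T$.
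2. *Completeness.* Let $F\subseteq T$. Let $R$ be disjoint from $F$ and consist of a possibly empty suffix of each track. Suppose that $\mathrm{Moves}(x)\subseteq R\cup F$ for the first vertex $x$ of each nonempty suffix. Then $R$ contains every track vertex reachable from $R$ in $H-F$.

The *size* of the sparsifier is $\sum_\tau\bigl(1+\max_{x\in\tau}|\mathrm{Moves}(x)|\bigr)$, where $\tau$ ranges over the tracks.

Tracks are represented implicitly, so their lengths do not count toward the size.

**Definition 2.2 (Retreat).** Fix $F\subseteq T$. For a track vertex $x\notin F$, let $\mathrm{Retreat}(x)$ be the earliest vertex of its track that is strongly connected to $x$ in $H-F$.

**Theorem 2.3.** *Suppose we have a track sparsifier of $(H,T)$ of size $h$, in which each move and the track containing it can be produced in time $t_m$. Let $F\subseteq T$ and $s\in T\setminus F$. All terminals reachable from $s$ in $H-F$ can be found*

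1. *in time $O(h^2(t_m+t_r))$, if a retreat takes time $t_r$;*
2. *in time $O(h(t_m+\log h))$, if $H$ is acyclic and a topological numbering is given.*

The rest of this section proves the theorem.

**Data Structure.** Each track $\tau$ has a pointer $p(\tau)$, which is either undefined or a vertex of $\tau$. Let $R$ be the union of the suffixes that start at the defined pointers. In round $0$, we set the pointer of the track $\{s\}$ to $s$.

**Handling Queries.** In round $j\ge1$, collect the moves of all pointers set in round $j-1$, and discard those in $F$. For each track $\tau$ that contains a collected vertex, let $y$ be the earliest one. If $p(\tau)$ is undefined or $y<p(\tau)$, set
$$p(\tau)\gets\mathrm{Retreat}(y).$$
Stop after a round that changes nothing, and output $R\cap T$.

**Correctness.** A track with more than one vertex contains no failure. By soundness and the definition of a retreat, every vertex of $R$ is therefore reachable from $s$ in $H-F$. At termination, the moves of each pointer have been processed, so they lie in $R\cup F$. By completeness, $R$ contains every reachable terminal.

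**Running Time.** A pointer value set in round $j\ge 1$ comes from a move of a value set in round $j-1$. Tracing back gives values
$$x_0=s,\ x_1,\ \dots,\ x_j,$$
where $x_i$ was set in round $i$ and reaches $x_{i+1}$ in $H-F$.

Suppose that $x_a$ and $x_b$ lie on the same track, with $a<b$. Pointers only move backward, so $x_b<x_a$. Then $x_b$ reaches $x_a$ along the track, and $x_a$ reaches $x_b$ along the sequence. The two vertices are strongly connected in $H-F$. This is impossible, because $x_a$ is the earliest vertex of its strongly connected component on that track.

So the $x_i$ lie on distinct tracks, and $j<h$. Each round uses at most $h$ moves and $h$ retreats. This proves part 1.

**Acyclic Graphs.** Here $\mathrm{Retreat}(x)=x$. Instead of using rounds, repeatedly process the moves of the unprocessed pointer with the smallest topological number. A move never decreases this number. Once $p(\tau)$ has been processed, no vertex produced later can precede it on $\tau$. Each track is thus processed at most once, and a binary heap gives part 2. ∎

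## 3 Track Sparsifiers for Planar Digraphs

In this section, $G$ is a weakly connected planar digraph on $n$ vertices whose underlying undirected graph is simple. Subdividing every edge twice ensures simplicity. We prove the following theorem.

**Theorem 3.1.** *In $O(n\log n)$ time and space, one can compute induced subgraphs of $G$, called windows, and a data structure with these properties.*

1. *Every vertex lies in at most three windows. One of them, its home window, contains every directed path through that vertex.*
2. *Every strongly connected component of $G$ that meets a window is contained in it.*
3. *Given a window $W$ and a nonempty set $T\subseteq V(W)$, a track sparsifier of $(W,T)$ of size $O(|T|\log n)$ can be produced in $O(|T|\log^2 n)$ time. It has $t_m=O(\log n)$.*
4. *Every track is a vertical path of one fixed rooted spanning tree $\mathbf T$ of $G$.*

A path in a rooted tree is *vertical* if one of its ends is an ancestor of the other.

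### 3.1 Layers and windows

We recall Thorup's layering. Choose a vertex $r$, and let $L_0$ be the set of vertices reachable from $r$. For odd $i$, let $L_i$ consist of the remaining vertices that reach $L_{<i}$. For even $i>0$, let it consist of the remaining vertices reachable from $L_{<i}$.

The set $L_{\le i}$ is closed under successors when $i$ is even, and under predecessors when $i$ is odd. Hence every strongly connected component lies in one layer.

Every directed path lies in two consecutive layers. To see this, take a vertex $v$ of the path whose layer index $i$ is minimum. One side of the path from $v$ lies in $L_{\le i}$ by closure. The other side lies in $L_{\le i+1}$ by the definition of the next layer.

The searches that compute the layers take linear time and produce a spanning tree $\mathbf T$ rooted at $r$. The parent of a vertex in $L_i$ lies in $L_{i-1}\cup L_i$. The parent edge points away from the root if $i$ is even, and toward it if $i$ is odd.

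Define $W_i=G[L_{i-1}\cup L_i\cup L_{i+1}]$, and make it the home window of the vertices in $L_i$. Properties 1 and 2 follow.

We enclose each window $W_i$ in a triangulation, which we call its *frame*.

1. Delete $L_{>i+1}$, and contract the connected set $L_{<i-1}$ to a vertex $\rho$. If that set is empty, attach a new vertex $\rho$ to $r$.
2. Remove loops and parallel edges. Attach extra leaves to $\rho$ if there are fewer than four vertices.
3. Embed the graph and add edges to obtain a simple plane triangulation.

The edges of $W_i$ are *real*. All other edges are auxiliary, and no directed path may use them. The tree $\mathbf T$, together with the new vertices, gives a spanning tree of the frame rooted at $\rho$. After its first edge, each root path consists of at most three directed paths. The frames have total size $O(n)$.

### 3.2 Clusters, corners and sides

Fix a frame. The duals of its non-tree edges form a spanning tree on its triangles, with maximum degree three. We use Frederickson's topology trees.

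**Lemma 3.2 ([Fre97]).** *For a tree with $N$ nodes and maximum degree three, one can compute in $O(N)$ time a hierarchy of connected subtrees of height $O(\log N)$. Its root is the whole tree, and its leaves are the single nodes. Each non-leaf member is the disjoint union of at most two children. At most three tree edges leave each member.*

We call the resulting sets of triangles *clusters*. A *boundary edge* of a cluster $C$ has exactly one of its two triangles in $C$. Let $\partial C$ be the set of endpoints of the boundary edges. Equivalently, $\partial C$ consists of the vertices incident to triangles both in $C$ and outside it.

A vertex $x\in\partial C$ is *plain* in $C$ if both of the following hold:

- Its only boundary edges are its parent edge and one child edge.
- These two edges are real, and one enters $x$ while the other leaves it.

All other vertices of $\partial C$ are *corners*. As an exception, if $C$ is a single triangle, we declare all three of its vertices to be corners.

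The plain vertices, joined by boundary edges, form vertical directed paths. The *sides* of $C$ are the maximal such paths, together with a one-vertex path for each corner. The sides partition $\partial C$.

**Lemma 3.3.** *Every cluster has $O(1)$ sides.*

*Proof.* The claim is clear for a single triangle. In any other cluster, at most three boundary edges are non-tree edges. Let $Y$ be the set of their endpoints, so $|Y|\le6$.

Every vertex meets an even number of boundary edges. The set of boundary edges is therefore the sum modulo two of the fundamental cycles of its non-tree edges. In particular, its tree edges lie on the root paths of $Y$.

Consider the following $O(1)$ vertices:

- the vertices of $Y$ and their pairwise lowest common ancestors;
- on each root path of $Y$, the first two vertices and the at most two vertices where the direction changes.

Let $x$ be any other boundary vertex. It meets no non-tree boundary edge, and only one of its children lies on a root path of $Y$. So its boundary edges are exactly its parent edge and that child edge. These edges are real and consistently directed, so $x$ is plain.

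There are thus $O(1)$ corners. Each maximal path of plain vertices has a corner directly below its lowest vertex, and different paths have different such corners. ∎

A *passage* in $C$ is a directed path that uses real edges of triangles of $C$ and has no internal vertex in $\partial C$. A single vertex counts as a passage. For each vertex $x$ of $C$ and each side $\sigma$, we store
$$\begin{aligned}
\mathrm{first}_C(x,\sigma)&=\text{the earliest vertex of $\sigma$ at which a passage from $x$ ends},\\
\mathrm{last}_C(\sigma,x)&=\text{the latest vertex of $\sigma$ at which a passage to $x$ starts}.
\end{aligned}$$
If $x$ lies on a side $\pi$, we also store
$$\mathrm{next}_C(x,\sigma)=\min\{\mathrm{first}_C(x',\sigma):x'\in\pi,\ x'\ge x\}.$$
A value is undefined if no suitable passage exists.

To compute $\mathrm{first}_C(\cdot,\sigma)$, search backward from the vertices of $\sigma$ in increasing order. Each vertex keeps the first value assigned to it. Each non-boundary vertex is expanded only once, and a boundary vertex is expanded only when it starts a search. This takes $O(|C|)$ time. The values $\mathrm{last}_C$ are computed symmetrically, and the values $\mathrm{next}_C$ are suffix minima.

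Each triangle belongs to $O(\log n)$ clusters. All sides and tables therefore take $O(n\log n)$ time and space.

### 3.3 Adding terminals

We maintain a partition $\mathcal P$ of the triangles into clusters, called *parts*. Initially the root cluster is the only part.

$\mathrm{AddTerminal}(v)$ marks the two triangles incident to the parent edge of $v$. It then replaces each part containing a marked triangle by its children, until each marked triangle is a part by itself. This takes $O(\log n)$ time and adds $O(\log n)$ parts. Write $\mathcal P(T)$ for the partition obtained by adding all vertices of $T$.

**Lemma 3.4.** *Each $v\in T$ is a corner of every part of $\mathcal P(T)$ that has $v$ as a vertex.*

*Proof.* This holds by definition for marked triangles. Let $C$ be any other part that has $v$ as a vertex. Since $v$ is also incident to a marked triangle, $v\in\partial C$. If $v$ were plain, its parent edge would be a boundary edge of $C$. Then $C$ would contain a marked triangle, a contradiction. ∎

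The degree of $v$ does not enter this argument, which is why we can handle vertex failures.

Let $U=\bigcup_{C\in\mathcal P(T)}\partial C$, and let $K$ be the set of all corners of all parts. Then $T\subseteq K\subseteq U$ and $|K|=O(|T|\log n)$. The *tracks* are the single vertices of $K$, together with the maximal subpaths of sides that avoid $K$.

**Lemma 3.5.** *The tracks partition $U$. A track that meets a part lies within one side of that part. The number of pairs consisting of a track and a part that it meets is $O(|T|\log n)$.*

*Proof.* If $x$ is plain in a part, that part contains one of the two triangles at the parent edge of $x$. So $x$ is plain in at most two parts.

Let $x\in U\setminus K$. It belongs to at least two parts and is plain in each of them, so it belongs to exactly two. An edge at $x$ is a boundary edge of one of these parts exactly when it is a boundary edge of the other. Their sides through $x$ therefore agree in both directions until a vertex of $K$ is met. This proves the first two claims.

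Each track outside $K$ has a distinct vertex of $K$ directly below it. Hence there are at most $2|K|$ tracks. Each track meets at most two parts in which it is not a corner, and each part has $O(1)$ corners. This gives the last claim. ∎

**Lemma 3.6.** *A directed path in the window with no internal vertex in $U$ is a passage in some part.*

*Proof.* All triangles at a vertex outside $U$ belong to one part. Consecutive internal vertices share a triangle, so they all determine the same part. If the path has no internal vertex, take any part with a triangle containing it. ∎

### 3.4 Putting everything together

*Proof of Theorem 3.1.* It remains to prove property 3, since property 4 holds by construction.

For $x\in U$, consider each part $C$ containing $x$, and let $\pi$ be its side through $x$. Put the following vertices into $\mathrm{Moves}(x)$:

- (a) $\mathrm{next}_C(x,\sigma)$, for each side $\sigma$ of $C$ for which it is defined;
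- (b) the first vertex of $\pi$ after the track of $x$, if there is one.

By Lemmas 3.3 and 3.5, the size is $O(|T|\log n)$.

*Soundness.* A move follows $\pi$ for zero or more steps and then possibly takes a passage. Its internal vertices are plain or non-boundary vertices of $C$. By Lemma 3.4, none of them is a terminal.

*Completeness.* Let $F$ and $R$ be as in Definition 2.1. First, if $R$ contains a vertex of a side, it contains all later vertices of that side. This follows by repeatedly applying (b), because a side made of plain vertices contains no terminal.

Now take a path in $W-F$ from $R$ to a vertex of $U$, and cut it at its vertices in $U$. By Lemma 3.6, each piece is a passage from some $x$ to some $y$ in a part $C$, with $x,y\in\partial C$. It suffices to show that $x\in R$ implies $y\in R$.

Let $x_0$ be the first vertex of $R$ on the track of $x$. By Lemma 3.5, $x_0$ and $x$ lie on the same side of $C$, and $x_0\le x$. Let $\sigma$ be the side containing $y$. Then
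$$y_0:=\mathrm{next}_C(x_0,\sigma)\le y.$$
Either $\sigma=\{y\}$ or $\sigma$ contains no terminal, so $y_0\notin F$. By (a), $y_0\in R$, and hence $y\in R$.

*Running time.* Sort $K$ in preorder. With precomputed ancestor tests, one scan links each vertex of $K$ to its nearest proper ancestor in $K$. For each side made of plain vertices, follow these links from the corner below it. This lists the vertices of $K$ on that side in order, and so identifies its tracks.

Each vertex of $K$ is listed at most twice, so the total time is $O(|K|\log n)$. A move then takes one table lookup and one binary search on the target side. The marks are undone after the query. ∎

## 4 Retreating via Planar Duality

Let $G$ and $\mathbf T$ be as in Section 3, and fix a plane embedding of $G$. For $F\subseteq V(G)$, call an edge of $G-F$ *blocking* if it lies on no directed cycle of $G-F$. This section proves the following theorem.

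**Theorem 4.1.** *After $\tilde O(n)$ preprocessing, a set $F$ of at most $k$ vertices can be processed in $\tilde O(k^2)$ time. Then, for any vertical path of $\mathbf T$ that avoids $F$, its highest and lowest blocking edges can be found, or shown not to exist, in $\tilde O(k)$ time.*

### 4.1 Blocking edges in the dual

Let $D$ be the dual digraph of $G$. For each edge $q$ of $G$, it has an edge from the face on the left of $q$ to the face on its right. We subdivide that dual edge by a vertex $x_q$.

We use two standard facts. A *bond* is a minimal nonempty edge cut.

- **Minty's lemma [Min66].** Let $E_0$ be a set of edges and let $q\notin E_0$. Exactly one of the following holds: $q$ lies on a directed cycle avoiding $E_0$; or $q$ lies in a bond whose edges outside $E_0$ all cross in the same direction.
- **Planar duality.** The bonds of a connected plane graph correspond to the cycles of its dual. Edges cross a bond in the same direction exactly when their duals have the same direction along the cycle.

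For a vertex $v$ of $G$, write $v\Rightarrow q$ if $D$ has a path from a face incident to $v$ to $x_q$. Define $q\Rightarrow v$ symmetrically.

Let $J$ be the digraph on $F$ with an edge $(v,w)$, for $v\ne w$, whenever $D$ has a path from a face incident to $v$ to a face incident to $w$. This path may have length zero. We call the strongly connected components of $J$ *classes*.

**Lemma 4.2.** *An edge $q$ of $G-F$ is blocking if and only if at least one of the following holds:*

1. *$q$ lies on no directed cycle of $G$;*
2. *$v\Rightarrow q$ and $q\Rightarrow w$ for some $v,w$ in one class, possibly with $v=w$.*

*Proof.* Let $E_0$ be the set of edges incident to $F$. By the two facts above, $q$ is blocking exactly when $x_q$ lies on a directed cycle after the duals of $E_0$ are made two-way.

The duals of the edges at a vertex $v$ connect precisely the faces incident to $v$. Making them two-way has the same effect on reachability between faces as adding a vertex $\hat v$ joined in both directions to those faces. Let $D_F$ be $D$ with such a vertex for each $v\in F$. Then $q$ is blocking exactly when $x_q$ lies on a directed cycle of $D_F$.

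A cycle through $x_q$ that avoids the new vertices exists exactly in case 1. Now consider a cycle that meets them. Starting from $x_q$, let $\hat w$ be the first new vertex on it and $\hat v$ the last. Then $q\Rightarrow w$ and $v\Rightarrow q$. The new vertices on the cycle form a closed walk in $J$, so case 2 holds.

Conversely, in case 2, a path from $w$ to $v$ in $J$ completes a closed walk through $x_q$ in $D_F$. ∎

Every path in this characterization lies in the fixed graph $D$.

### 4.2 Describing reachable sets by thresholds

Let $H$ be a planar digraph on $m$ vertices, preprocessed as in Section 3. For each vertex $x$, fix one triangle incident to $x$ in the frame of its home window. The $O(\log m)$ clusters containing this triangle are the *home clusters* of $x$.

We also build Thorup's oracle for $H$. It takes $O(m\log m)$ time and space and answers a reachability query in constant time [Tho04].

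**Lemma 4.3.** *Given $Z\subseteq V(H)$, one can compute in $\tilde O(|Z|^2)$ time a family $\mathcal C_H(Z)$ of $O(|Z|\log m)$ clusters, and thresholds $a_\sigma,b_\sigma$ for each of their sides, with the following properties.*

1. *Every vertex that reaches $Z$ or is reachable from $Z$ has a home cluster in $\mathcal C_H(Z)$.*
2. *If $C\in\mathcal C_H(Z)$ is a home cluster of $x$, then*
$$\begin{aligned}
Z\text{ reaches }x&\iff \mathrm{last}_C(\sigma,x)\ge a_\sigma\ \text{ for some side $\sigma$ of }C,\\
x\text{ reaches }Z&\iff \mathrm{first}_C(x,\sigma)\le b_\sigma\ \text{ for some side $\sigma$ of }C.
\end{aligned}$$

*A comparison involving an undefined value is false.*

*Proof.* For each window $W$ that meets $Z$, compute $\mathcal P(Z\cap V(W))$. Let $\mathcal C_H(Z)$ consist of all their parts. Every vertex lies in at most three windows, which gives the size bound.

Let $a_\sigma$ be the earliest vertex of $\sigma$ reachable from $Z$ in $H$. Let $b_\sigma$ be the latest vertex of $\sigma$ that reaches $Z$. Both are undefined on auxiliary vertices. Since $\sigma$ is a directed path, each threshold can be found by binary search, using $|Z|$ oracle queries per step. The total time is $\tilde O(|Z|^2)$.

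A path between $Z$ and $x$ lies in the home window of $x$. That window therefore meets $Z$, and one of its parts contains the triangle fixed for $x$. This proves property 1.

For property 2, suppose that $Z$ reaches $x$. Let $U$ be the set of boundary vertices of the parts in the home window of $x$. A path from $Z$ to $x$ starts in $U$. Let $y$ be its last vertex in $U$.

We claim that the subpath from $y$ to $x$ is a passage in $C$. If $y=x$, this is immediate. Otherwise $x\notin U$, so $C$ is the only part containing $x$, and Lemma 3.6 applies. For the side $\sigma$ of $C$ containing $y$, we obtain
$$a_\sigma\le y\le\mathrm{last}_C(\sigma,x).$$

Conversely, suppose $a_\sigma\le\mathrm{last}_C(\sigma,x)$. Then we can go from $Z$ to $a_\sigma$, follow $\sigma$, and take a passage to $x$. The second equivalence is symmetric. ∎

### 4.3 Covering the blocking edges by boxes

We want to treat all faces around a failed vertex as one source and also as one sink. Adding both a source and a sink in the same dual face may destroy planarity, so we use several graphs.

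For $S\subseteq V(G)$, obtain $D_S$ from $D$ by placing a vertex $\hat v$ in the dual face of each $v\in V(G)$.

- If $v\in S$, add edges from $\hat v$ to all faces incident to $v$.
- If $v\notin S$, add edges from those faces to $\hat v$.

The graph $D_S$ is connected and planar, and has size $O(n)$. No directed path has a vertex $\hat v$ in its interior. Hence, for $v\in S$, the vertex $\hat v$ reaches $x_q$ exactly when $v\Rightarrow q$. For $w\notin S$, the vertex $x_q$ reaches $\hat w$ exactly when $q\Rightarrow w$.

Give the vertices of $G$ distinct binary names. Let $\mathcal S$ contain $V(G)$, the empty set, and, for each bit position and bit value, the set of vertices with that value in that position. Then $|\mathcal S|=O(\log n)$. For all $v\ne w$, some $S\in\mathcal S$ contains $v$ but not $w$. We preprocess each $D_S$ for Lemma 4.3, subdividing edges to make it simple.

A *box* is a tuple $(C,\sigma,a;\ C',\sigma',b)$. Here $C$ and $C'$ are clusters, possibly of different graphs $D_S$, with respective sides $\sigma$ and $\sigma'$. An edge $q$ of $G$ *lies in the box* if $C$ and $C'$ are home clusters of $x_q$ in their graphs, and
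$$\mathrm{last}_C(\sigma,x_q)\ge a,\qquad \mathrm{first}_{C'}(x_q,\sigma')\le b.$$

**Lemma 4.4.** *Given $F$, one can compute in $\tilde O(k^2)$ time a list of $O(k\log^2 n)$ boxes such that an edge satisfies condition 2 of Lemma 4.2 if and only if it lies in a listed box.*

*Proof.* First compute $J$ and its classes. Each ordered pair $v\ne w$ needs one oracle query, in a graph $D_S$ with $v\in S$ and $w\notin S$. Then list boxes of two kinds.

1. For each class $Z$ and each $S\in\mathcal S$, apply Lemma 4.3 to $\hat Z=\{\hat v:v\in Z\}$ in $D_S$. For each resulting cluster $C$ and each ordered pair $\sigma,\sigma'$ of its sides, possibly equal, list $(C,\sigma,a_\sigma;\ C,\sigma',b_{\sigma'})$.
2. For each $v\in F$, apply Lemma 4.3 to $\{\hat v\}$ in $D_{V(G)}$ and in $D_\emptyset$. For each cluster $C$ of the first family, each cluster $C'$ of the second, and all their respective sides $\sigma,\sigma'$, list $(C,\sigma,a_\sigma;\ C',\sigma',b_{\sigma'})$.

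The classes partition $F$, and every cluster has $O(1)$ sides. So each kind contributes $O(k\log^2 n)$ boxes, and the total time is $\tilde O(k^2)$.

If $q$ lies in a box of the first kind, Lemma 4.3 shows that $\hat Z$ reaches $x_q$ and $x_q$ reaches $\hat Z$ in $D_S$. Hence $v\Rightarrow q$ and $q\Rightarrow w$ for some $v,w\in Z$. A box of the second kind gives the same conclusion with $v=w$.

Conversely, suppose $v\Rightarrow q$ and $q\Rightarrow w$, with $v,w$ in a class $Z$. If $v\ne w$, choose $S\in\mathcal S$ containing $v$ but not $w$. In $D_S$, the vertex $x_q$ both reaches $\hat Z$ and is reachable from it. Lemma 4.3 gives one home cluster of $x_q$ in which both inequalities hold. So $q$ lies in a box of the first kind.

If $v=w$, apply Lemma 4.3 separately in $D_{V(G)}$ and in $D_\emptyset$. This puts $q$ in a box of the second kind. ∎

### 4.4 Putting everything together

*Proof of Theorem 4.1.* Traverse $\mathbf T$ in preorder, always visiting first a child with the largest subtree. Give each tree edge $q$ the number $\nu(q)$ of its lower endpoint. Numbers increase downward, and the edges of any vertical path occupy $O(\log n)$ intervals of numbers.

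For each tree edge $q$, consider all pairs $C,C'$ of home clusters of $x_q$ in the graphs $D_S$, and all their respective sides $\sigma,\sigma'$. Whenever its coordinates are defined, store the point
$$\bigl(\nu(q),\ \mathrm{last}_C(\sigma,x_q),\ \mathrm{first}_{C'}(x_q,\sigma')\bigr)$$
under the key $(C,\sigma,C',\sigma')$. This gives $O(n\log^4n)$ points in total.

For each key that occurs, build a three-dimensional range tree, and keep the keys in sorted order. Also store a sorted list of the numbers of tree edges that lie on no directed cycle of $G$. All this takes $\tilde O(n)$ time and space.

Given $F$, compute the boxes of Lemma 4.4. Given a vertical path, consider each of its intervals together with each box. The edges that lie in both form an orthogonal range under one key. Their smallest and largest numbers can be found in polylogarithmic time, by binary search with range-emptiness queries. Search the sorted list in each interval as well.

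By Lemmas 4.2 and 4.4, the smallest and largest numbers found identify the highest and lowest blocking edges. The time is $\tilde O(k)$. ∎

## 5 Reachability under Failures and Insertions

We now combine the sparsifier with the retreat structure.

**Theorem 5.1.** *An $n$-vertex planar digraph $G$ can be preprocessed deterministically in $\tilde O(n)$ time and space to answer the following query. The query gives a source $s$, a nonempty set $X$ of targets, and a set $F$ of failed vertices and edges. Let $k=|X|+|F|$. The targets reachable from $s$ in $G-F$ are reported in $\tilde O(k^3)$ time.*

*If $G$ is acyclic, preprocessing takes $O(n\log n)$ time and space, and a query takes $O(k\log^2n)$ time.*

*Proof.* Subdivide every edge twice. An edge failure then becomes the failure of one subdivision vertex, and the graph still has size $O(n)$. Treat each weakly connected component separately, and apply Theorems 3.1 and 4.1 to it.

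If $s$ has failed, report nothing. Otherwise, let $W$ be the home window of $s$. Every path from $s$ lies in $W$, so targets outside $W$ are unreachable. Build the track sparsifier of $W$ for
$$T=(F\cup X\cup\{s\})\cap V(W).$$
It has size $h=O(k\log n)$. If $G$ is acyclic, part 2 of Theorem 2.3 gives the claimed bound, and Theorem 4.1 is not needed.

In general, process $F$ with Theorem 4.1. By property 2 of Theorem 3.1, two vertices of $W-F$ are strongly connected in $W-F$ exactly when they are strongly connected in $G-F$.

To compute $\mathrm{Retreat}(x)$, find the last blocking edge before $x$ on its track. This takes $\tilde O(k)$ time, because the track is vertical in $\mathbf T$. Return the head of that edge, or the first vertex of the track if there is no such edge.

Every edge between the returned vertex and $x$ lies on a directed cycle of $G-F$, so the two vertices are strongly connected. No earlier vertex is strongly connected to $x$, since that would put the blocking edge on a directed cycle. The retreat is therefore correct.

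Part 1 of Theorem 2.3 now gives query time $\tilde O(h^2k)=\tilde O(k^3)$. ∎

**Corollary 5.2.** *The same oracle decides whether $s$ reaches $t$ after a batch of at most $k$ failures and edge insertions, in $\tilde O(k^4)$ time. The inserted edges need not preserve planarity.*

*Proof.* Discard inserted edges that have a failed endpoint. Apply Theorem 5.1 from $s$ and from the head of each inserted edge. As targets, use $t$ and the tails of all inserted edges.

Form a digraph on these $O(k)$ vertices from the reported pairs and the inserted edges. Every path in the updated graph splits at its inserted edges into paths of $G-F$. So a search in this small digraph gives the answer. ∎

**Corollary 5.3.** *Let $1\le k\le n$. There is a deterministic reachability oracle for a planar digraph under edge insertions and deletions that preserve planarity. It has $\tilde O(n)$ preprocessing time, $\tilde O(n/k)$ amortized update time, and $\tilde O(k^4)$ worst-case query time. Updates need not respect an embedding.*

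*Proof.* Rebuild the oracle of Theorem 5.1 after every $k$ updates. Between rebuilds, record the net deletions and insertions, and answer queries with Corollary 5.2. ∎

For $0<\epsilon\le1$, taking $k=\lceil n^{\epsilon/4}\rceil$ gives the bounds stated in the abstract.
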